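\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title[Lower bounds for nodal sets from Harnack's inequality]
{Lower bounds on the Hausdorff measure \\ of nodal sets from Harnack's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The lower bound of Colding--Minicozzi and Sogge--Zelditch for the Hausdorff measure of nodal sets is proved using only Harnack's inequality and integration by parts. No parametrix is needed, and the same short argument yields Logunov's sharp lower bound.
\end{abstract}

\maketitle

Throughout, $(M,g)$ is a closed $C^\infty$ Riemannian manifold of dimension $n$, and $e_\la\not\equiv0$ is a real solution of
$$-\Delta_g e_\la=\la^2e_\la,\qquad \la>0.$$
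We wish to bound from below the $(n-1)$-dimensional Hausdorff measure $|Z_\la|$ of the nodal set $Z_\la=e_\la^{-1}(0)$. Yau conjectured that it is at least a multiple of $\la$. This was confirmed for surfaces by Br\"uning \cite{Br} and by Yau, and for analytic metrics by Donnelly and Fefferman \cite{DF}.

For smooth metrics in any dimension, Colding and Minicozzi \cite{CM} showed that
\begin{equation}\label{1}
\la^{1-\frac{n-1}2}\lesssim |Z_\la|.
\end{equation}
Other proofs are due to Hezari and Sogge \cite{HS}, Sogge and Zelditch \cite{SZ2}, and Steinerberger \cite{St}. All of them depend on eigenfunction estimates that come from oscillatory integrals. Logunov \cite{L2} later obtained the conjectured bound
\begin{equation}\label{2}
\la\lesssim|Z_\la|
\end{equation}
by a combinatorial analysis over many scales. This note gives a short proof of \eqref{2} that uses neither technique. Since $\la$ is at least the first positive frequency of $M$, \eqref{2} implies \eqref{1}. Unless we say otherwise, $c$, $C$ and implied constants depend only on $(M,g)$.

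We may assume that $|Z_\la|<\infty$, so that $e_\la$ does not vanish on any open set. As is customary, we pass to the harmonic function $u(x,t)=e^{\la t}e_\la(x)$ on $X=M\times\mathbb R$. Its zero set is $Z=Z_\la\times\mathbb R$, which is nonempty because $e_\la$ has mean zero on each component of $M$. For $q\in X$ put
$$D(q)=\operatorname{dist}(q,Z),\qquad m(q,r)=\log\sup_{B(q,r)}|u|.$$
Fix $r_0\le1$, below the injectivity radius, so small that in normal coordinates on any ball of radius $r_0$ distances and volumes are Euclidean up to a factor of $2$.

The one result we quote is Harnack's inequality in gradient form \cite{CY}: if $v\ge0$ is harmonic in $B(q,r)$ and $r\le r_0$, then
\begin{equation}\label{H}
|\nabla v(q)|\le Cv(q)/r.
\end{equation}
Taking $v=|u|$ gives
\begin{equation}\label{log}
\bigl|\nabla\log|u|\bigr|\le C/\min(D,r_0)\quad\text{off }Z.
\end{equation}
We also use two classical facts, whose proofs are recalled below. The first is the three balls inequality: if $0<s\le r$ and $4r\le R\le r_0$, then
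\begin{equation}\label{T}
m(q,r)-m(q,s)\le C\,\frac{\log(2r/s)}{\log(R/2r)}\,\bigl(m(q,R)-m(q,r)+1\bigr)+C.
\end{equation}
The second says that slow growth forces nodal area: if $p\in Z$ and $4r\le r_0$, then
\begin{equation}\label{A}
m(p,4r)-m(p,r)\le K\quad\Longrightarrow\quad \Hn\bigl(Z\cap B(p,4r)\bigr)\ge c\,e^{-nK}r^n.
\end{equation}

What we add is that growth is slow wherever the tubes around $Z$ are no larger than those around a hyperplane.

\begin{lemma}\label{lem}
Let $p\in Z$ and $5r\le r_0$, and suppose that
\begin{equation}\label{tube}
\Vol\{q\in B(p,5r):D(q)\le s\}\le A\,s\,r^n\quad\text{for all }0<s\le r.
\end{equation}
Then $m(p,4r)-m(p,r)\le K$, where $K$ depends only on $A$ and $(M,g)$.
\end{lemma}

To deduce \eqref{2}, we follow \cite{L2} and consider the least density of $Z$,
$$\theta=\inf\bigl\{s^{-n}\,\Hn(Z\cap B(p,s)):\ p\in Z,\ 0<s\le r_0/4\bigr\}.$$
The definition of Hausdorff measure gives $\Hn(Z_\la\times[-1,2])\lesssim|Z_\la|$, so $\theta<\infty$. Also $\theta>0$. Indeed, $m(p,r_0)-m(p,r_0/4)$ is continuous in $p$ and independent of $t$, hence bounded. For $r\le r_0/16$, \eqref{T} then gives $m(p,r_0)-m(p,4r)\le C_u\log(r_0/8r)$, with $C_u$ depending on $u$. A second use of \eqref{T} bounds $m(p,4r)-m(p,r)$ uniformly in $p$ and $r$, and \eqref{A} applies.

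Choose $p\in Z$ and $7r\le r_0/4$ with $\Hn(Z\cap B(p,7r))\le2\theta(7r)^n$. Given $s\le r$, take a maximal $2s$-separated subset of $Z\cap B(p,6r)$. The balls of radius $s$ about its points are disjoint and each contains nodal area at least $\theta s^n$, so there are at most $2(7r/s)^n$ of them. Their triples cover the set in \eqref{tube}. Thus \eqref{tube} holds with $A$ depending only on $(M,g)$, and Lemma \ref{lem} and \eqref{A} give
$$2\theta(7r)^n\ge c\,e^{-nK}r^n,\qquad\text{that is,}\qquad \theta\gtrsim1.$$

For bounded $\la$ this already proves \eqref{2}. For large $\la$, \eqref{log} and the identity $\partial_t\log|u|=\la$ show that $D\le C/\la$ everywhere. Hence $M\times[-1,2]$ contains $\gtrsim\la^{n+1}$ disjoint balls of radius $1/\la$ centered on $Z$, and
$$|Z_\la|\gtrsim\Hn(Z_\la\times[-1,2])\gtrsim\la^{n+1}\cdot\theta\la^{-n}\gtrsim\la,$$
which is \eqref{2}.

\medskip

To prove the lemma we show that if $\log|u|$ climbs to a height $L$, then it is that large on a sizable set, while its variation along a typical segment is only about $\sqrt L$.

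\begin{proof}[Proof of Lemma \ref{lem}]
Constants may now depend on $A$. Rescale the metric so that $r=1$, which does not affect \eqref{H}--\eqref{T}, and multiply $u$ by a constant so that $m(p,1)=0$. Use normal coordinates at $p$ and write $B_a=B(p,a)$. Note that $D\le5\le r_0$ on $B_5$ in the new units.

Let $k=8(n+1)$, and let $q_*$ maximize $(5-|q|)^k\log^+|u(q)|$ on $\overline{B_5}$. Put $b=5-|q_*|$ and $L=\log^+|u(q_*)|$. Then $m(p,4)\le b^kL\le5^kL$. So we may assume that $b^kL\ge1$, and it suffices to reach a contradiction when $L$ is large. Set
$$\e=L^{-1/k}\le b,\qquad \delta=\e^2,\qquad \rho=e^{-\sqrt L}.$$
If $|q|\le|q_*|+5\delta$ then $5-|q|\ge(1-5\e)b$, so by maximality
\begin{equation}\label{top}
\log|u|\le(1-5\e)^{-k}L\le L+C\e L\le2L\quad\text{on }B_{|q_*|+5\delta}.
\end{equation}

\emph{Step 1: $u$ is large on a sizable set.} Let
$$E=\{q:\ |q-q_*|<\delta/2,\ D(q)>2/L\}.$$
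By \eqref{tube}, $\Vol E\ge c\,\delta^{n+1}-2A/L\gtrsim L^{-1/4}$. If $q\in E$, then $m(q,\delta)\ge L$, and $m(q,4\delta)\le L+C\e L$ by \eqref{top}. Thus \eqref{T}, with radii $1/L$, $\delta$, $4\delta$, gives $m(q,1/L)\ge L-C\e L\log L$. By \eqref{log}, $\log|u|$ varies by at most $C$ on $B(q,1/L)$. Since $\e\log L\to0$ as $L\to\infty$, we get
\begin{equation}\label{high}
\log|u|\ge L/2\quad\text{on }E.
\end{equation}

\emph{Step 2: $u$ grows little at scale $\rho$.} Write $m^+=\max(m,0)$, and for $q$ in $\Omega=B_{|q_*|+\delta}$ let
$$\omega(q)=m^+(q,2\rho)-m^+(q,\rho)\ge0.$$
If $\omega(q)\ne0$, then $m(q,2\rho)>0$, while $m(q,\delta)\le2L$ by \eqref{top}. So \eqref{T}, with radii $\rho$, $2\rho$, $\delta$, gives
$$\omega(q)\le\frac{CL}{\log(\delta/4\rho)}+C\lesssim\sqrt L.$$
By \eqref{tube}, the region $D\le4\rho$ therefore contributes $O(\rho\sqrt L)$ to $\int_\Omega\omega$. Where $D>4\rho$, \eqref{log} gives $\omega\lesssim\rho/D$. This region is covered by $\{D>1\}$ and $O(\sqrt L)$ shells $\{2^{-j-1}<D\le2^{-j}\}$, $j\ge0$, and by \eqref{tube} each of these sets contributes $O(\rho)$. Hence
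\begin{equation}\label{var}
\int_\Omega\omega\lesssim\rho\sqrt L.
\end{equation}

\emph{Step 3: slide $E$ to the origin.} Let $J=\lceil10/\rho\rceil$. For $q\in E$ the points $q_j=q-(j/J)q_*$, $0\le j\le J$, lie in $\Omega$, and $B(q_{j-1},\rho)\subset B(q_j,2\rho)$. Thus
$$m^+(q_{j-1},\rho)\le m^+(q_j,\rho)+\omega(q_j).$$
Now $m^+(q_0,\rho)\ge L/2$ by \eqref{high}, and $m^+(q_J,\rho)=0$ because $B(q_J,\rho)\subset B_1$. Summing gives $L/2\le\sum_{j=1}^J\omega(q_j)$. Integrate this over $q\in E$ with respect to Lebesgue measure. Each map $q\mapsto q_j$ is a translation, so \eqref{var} yields
$$L^{3/4}\lesssim L\Vol E\lesssim J\int_\Omega\omega\lesssim L^{1/2},$$
which is false for large $L$.
\end{proof}

For completeness, here are the usual proofs of the two classical facts. The first is the frequency argument of Almgren and of Garofalo and Lin \cite{GL}. For the second, compare \cite[\S2]{LPS}.

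\begin{proof}[Proof of \eqref{T}]
Let $r$ be the distance from $q$, and let $V=r\nabla r$, so that $\nabla V=\mathrm{Id}+O(r^2)$. Put
$$h(r)=\int_{\partial B(q,r)}u^2,\qquad I(r)=\int_{B(q,r)}|\nabla u|^2=\int_{\partial B(q,r)}u\,\partial_ru.$$
Both are positive, since $\partial_tu=\la u$ does not vanish on any ball. Differentiating $h$, and applying the divergence theorem to $|\nabla u|^2V-2(Vu)\nabla u$, we find
$$h'=2I+\Bigl(\frac nr+O(r)\Bigr)h,\qquad I'=2\int_{\partial B(q,r)}(\partial_ru)^2+\Bigl(\frac{n-1}r+O(r)\Bigr)I.$$
By Cauchy--Schwarz, $\beta=rI/h$ satisfies $(\log\beta)'\ge-Cr$. So $\beta(s)\le C\beta(r)$ for $s\le r\le r_0$. Moreover $\ell=\frac12\log(r^{-n}h)$ satisfies $\ell'=\beta/r+O(r)$. In particular $\ell$ increases up to a bounded error, so $u(q)^2\le Cr^{-n}h(r)$, and $u(q)^2$ is at most $C$ times the mean of $u^2$ over $B(q,r)$. Using this at each point of $B(q,r)$ gives the second of the inequalities
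$$\ell(r)-C\le m(q,r)\le\ell(2r)+C,$$
and the first is trivial. Therefore
\begin{align*}
m(q,r)-m(q,s)&\le\ell(2r)-\ell(s)+C\le C\beta(2r)\log(2r/s)+C,\\
m(q,R)-m(q,r)&\ge\ell(R)-\ell(2r)-C\ge c\,\beta(2r)\log(R/2r)-C.
\end{align*}
Eliminating $\beta(2r)$ gives \eqref{T}.
\end{proof}

\begin{proof}[Proof of \eqref{A}]
Normalize as in the lemma, so that $r=1$ and $\sup_{B_1}|u|=1$, and let $a=\sup_{B_2}u$. The function $a-u$ is nonnegative on $B_2$ and equals $a$ at $p$, so $a-u\le Ca$ on $B_1$ by \eqref{H}. Hence $a\ge c$. The same holds for $-u$, so there are $q_\pm\in B_2$ with $\pm u(q_\pm)\ge c$. Applying \eqref{H} to $e^K-u$ gives $|\nabla u|\le Ce^K$ on $B_3$. Thus whenever $|w|<ce^{-K}$, the function $u$ changes sign on the segment from $q_-+w$ to $q_++w$. The projection of $Z\cap B_3$ along these segments then contains an $n$-dimensional disc of radius $ce^{-K}$.
\end{proof}

The choice of $\rho$ deserves a comment. In Step 2, approaching $Z$ to within $\rho$ costs $\log(1/\rho)$ by Harnack's inequality, and crossing $Z$ costs $L/\log(1/\rho)$ by the three balls inequality. If $\rho$ were a power of $L$, only a logarithm would be gained, too little to make up for the small volume of $E$. The two costs balance at the exponentially small scale $\rho=e^{-\sqrt L}$. That scale is available because a ball of nearly least density satisfies \eqref{tube} for every $s\le r$.

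We close by comparing this argument with earlier ones.

\begin{itemize}
\item Sogge and Zelditch \cite{SZ2} obtain \eqref{1} from the identity $\la^2\int_M|e_\la|=2\int_{Z_\la}|\nabla e_\la|$ of \cite{SZ1} and the bound $\|\nabla e_\la\|_\infty\lesssim\la^{\frac{n+1}2}\|e_\la\|_1$. The deduction is immediate, but the bound rests on a parametrix for the wave equation and on stationary phase \cite[Lemma 5.1.3]{So}, and the identity on Green's formula in nodal domains, whose boundaries may be singular. None of this is needed here, and neither are the $L^p$ estimates used in \cite{CM}.

\item The ball of nearly least density and the passage from $\theta\gtrsim1$ to \eqref{2} are taken from Logunov \cite{L2}, and \eqref{top} and Step 1 are variants of his estimates near a maximum \cite[\S\S3--4]{L2}. Steps 2 and 3, which appear to be new, replace his count of cubes with large doubling index, which depends on \cite{L1}, and his construction of tunnels.

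\item The closest work is that of Wang \cite{W}, who combines a ball of nearly least density with fractional moments of $\nabla\log|u|$ to reprove the local bound $\theta\gtrsim1$ for harmonic functions on Euclidean space. His method uses holomorphic extension, and \cite{W} makes no claim for variable coefficients. Lemma \ref{lem} needs no analyticity, which is why it applies to eigenfunctions of smooth metrics.
\end{itemize}

\end{document}
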